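\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newcommand{\db}{\overline{\partial}}
\newcommand{\bP}{{\bf P}}
\newcommand{\cX}{{\cal X}}

\begin{document}

\title{The Weil-Petersson completion of Calabi-Yau moduli spaces and the distance conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper determines how a Calabi-Yau manifold can change when one travels a given distance in its moduli space. We start with the setting and its history.

By a Calabi-Yau manifold we mean a connected projective manifold $X$ of dimension $n$ with trivial canonical bundle. For an ample line bundle $L$, Yau's theorem gives a unique Ricci-flat K\"ahler metric $\omega\in 2\pi c_1(L)$. The base of a family of such pairs carries the {\it Weil-Petersson metric}. If $\Omega$ is a holomorphically varying, nowhere zero $n$-form on the fibres, this metric is
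$$ |v|^2=\sum K_{a\bar b}\,v^a\overline{v^b},\qquad K=-\log\|\Omega\|^2,\qquad \|\Omega\|^2=i^{n^2}\int_X\Omega\wedge\overline\Omega. $$
We write $d$ for the associated length distance. It is usually incomplete, and one wants to know its completion.

For K3 surfaces the answer follows from the work of Kobayashi-Todorov \cite{KT} and Anderson \cite{An}: one adds K3 orbifolds. In any dimension, degenerations {\it over a curve} are well understood. Wang \cite{W1} gave a Hodge-theoretic criterion for finite distance. The work of Wang \cite{W1,W2}, Rong-Zhang \cite{RZ}, Tosatti \cite{To} and Takayama \cite{Ta} shows that it is equivalent to a diameter bound for the Ricci-flat metrics, and also to the existence, after base change, of a limit with canonical singularities. Zhang \cite{Zh} enlarged the moduli space by such limits and showed that each new point ends a curve of finite length.

These results do not identify the completion, because a path in a base of higher dimension need not stay near any algebraic curve. Wang conjectured that his criterion holds over any base. The closest result known to us is that of Lee \cite{Lee}, who proved it outside codimension two and obtained partial results in codimension two for threefolds.

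Let $M$ be a connected component of the moduli space of polarised Calabi-Yau manifolds. Let $M^+$ be the normal complex space obtained by adding the polarised limits with canonical singularities and normalising. The precise definition is in Section 4.

\begin{thm}\label{main}
Suppose that the members of $M$ have $H^1(X,{\cal O})=0$. Then the identity map of $M$ extends to a homeomorphism from $M^+$ to the Weil-Petersson completion of $M$. Closed balls in the completion are compact.
\end{thm}

There is a companion question about large distances. The {\it distance conjecture} of Ooguri and Vafa \cite{OV} predicts that at distance $d$ from a fixed point there is an infinite tower of states with masses exponentially small in $d$. The geometric candidates are the Kaluza-Klein modes, whose squared masses are the nonzero eigenvalues $\lambda_1\leq\lambda_2\leq\dots$ of the Laplacian of the Ricci-flat metric. This has been tested numerically on a family of quintics \cite{AR}, and for one-parameter degenerations it follows from the diameter estimates of Li and Tosatti \cite{LT}. We prove it over any base, with the optimal rate.

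\begin{thm}\label{dist}
Let $\cX\to B$ be a smooth projective family of polarised Calabi-Yau $n$-folds over a smooth connected quasi-projective variety, and fix $b_0\in B$. There are constants $c_n$, depending only on $n$, and $C$, depending on the family and $b_0$, such that for all $b\in B$ and $k\geq1$
$$ C^{-1}e^{-c_n\,d(b_0,b)}\ \leq\ \lambda_k(X_b)\ \leq\ C\,k^2\,e^{-2d(b_0,b)/\sqrt n}. $$
The same holds with $B$ replaced by a component $M$ of the moduli space.
\end{thm}

The exponent $2/\sqrt n$ cannot be increased. For the $n$th power of an elliptic curve with modulus $\tau\to i\infty$ one has $d=\frac{\sqrt n}{2}\log{\rm Im}\,\tau+O(1)$, while $\lambda_1$ is a constant multiple of $1/{\rm Im}\,\tau$. The proof of Theorem \ref{dist} also settles Wang's conjecture for algebraic families.

\begin{cor}\label{wang}
Let $\overline B$ be a smooth compactification of $B$ with normal crossing boundary. Suppose that the local monodromies at a boundary point $o$ are unipotent, with logarithms $N_1,\dots,N_k$, and let $F_\infty$ be the limiting Hodge filtration at $o$. Then some path of finite length in $B$ converges to $o$ if and only if $N_jF^n_\infty=0$ for all $j$.
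\end{cor}

The scope of these statements is the following. They concern complex structure moduli with a fixed polarisation. They say nothing about K\"ahler moduli, or about the towers of wrapped branes studied through Hodge theory in \cite{GPV}. The constant $C$ is not effective and we have not optimised $c_n$.

We turn to the method, which we take from the work of Chen, Donaldson and Sun on K\"ahler-Einstein metrics \cite{CDS}, built on \cite{DS}. They have to follow Einstein metrics into a singular limit with no curvature bound, and in places with only integral control of the metric. Their device is that holomorphic sections of a fixed power of $L$ obey uniform bounds, together with their first derivatives. An error which is small in $L^2$ can then be corrected by H\"ormander's estimate, and the limit can be taken in a single Hilbert scheme. A Weil-Petersson path presents the same difficulty, since its speed is only the $L^2$ norm of the variation of the complex structure. In Section 2 we apply their argument infinitesimally, and show that the embedded variety moves at a speed bounded by the Weil-Petersson speed. This requires a diameter bound along the path, which we get by treating the first eigenfunction in a similar way.

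Section 3 contains upper bounds for the distance, which come from Hodge theory. Theorem \ref{main} is proved in Section 4. In Section 5 we adapt the test function of Li and Tosatti \cite{LT} to several parameters, and in Section 6 we deduce Theorem \ref{dist} and Corollary \ref{wang}. The Appendix derives the estimate for $\|\Omega\|$ that we need from the theorems of Cattani-Kaplan-Schmid and Kashiwara.

Throughout, $C_n$ denotes a dimensional constant, $f\asymp g$ means $C^{-1}g\leq f\leq Cg$, and $\mu$ is the volume measure of $\omega$ normalised to have mass one. Thus $\mu=i^{n^2}\Omega\wedge\overline\Omega/\|\Omega\|^2$.

\section{Estimates along a path}

\subsection{Overview}

Given a family $(\cX,L)\to B$, choose a Hermitian metric $h$ on $L$ whose curvature form $\omega_\cX$ restricts to the Ricci-flat form on each fibre. A tangent vector $v$ of type $(1,0)$ has a horizontal lift $V$, the lift which is $\omega_\cX$-orthogonal to the fibre. The restriction $A$ of $\db V$ to the fibre is the harmonic Kodaira-Spencer form, and
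$$ |v|^2=\int_X|A|^2\,d\mu $$
(see \cite{Schu,Ti}).

Let $b(s)$ be a smooth path in $B$. The contraction of $\omega_\cX$ with the horizontal lift of $\dot b$ vanishes on the fibres. So the flow of this lift identifies the fibres symplectically, and parallel transport along it identifies the line bundles together with their metrics and connections. The path becomes a family of complex structures $J_s$ on a {\it fixed} $(X,\omega,L,h,\nabla)$. The measure $\mu$ is fixed, the metrics $g_s=\omega(\cdot,J_s\cdot)$ are Ricci-flat, and
\begin{equation}\label{speed}
\|\dot J\|_{L^2(\mu)}+\|\dot g\|_{L^2(\mu)}\leq C_n|\dot b|.
\end{equation}
In each of the next two subsections we pair (\ref{speed}) with a pointwise gradient bound.

We need some standard facts about a compact Ricci-flat manifold of diameter $D$. By Li-Yau \cite{LY1} and Cheng \cite{Ch},
\begin{equation}\label{cheng}
\lambda_1\geq C_n^{-1}D^{-2},\qquad \lambda_k\leq C_nk^2D^{-2}.
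\end{equation}
Also ${\rm Vol}(X)\leq C_nD^{2n}$ by Bishop's inequality, so $\lambda_1$ is bounded above in any family.

\subsection{The first eigenvalue}

\begin{prop}\label{lip}
For any two points $b,b'\in B$,
$$|\log\lambda_1(X_b)-\log\lambda_1(X_{b'})|\leq C_n\,d(b,b').$$
In particular the diameter of $X_b$ is bounded on every Weil-Petersson ball.
\end{prop}

\begin{proof}
Along a path, $\lambda_1(s)$ is locally Lipschitz. Fix a point $s$ where it is differentiable, and a first eigenfunction $u$ of $g_s$ with $\int u^2d\mu=1$. Since $\mu$ is fixed, $u$ is an admissible test function for all nearby $s'$. Its Rayleigh quotient bounds $\lambda_1(s')$ from above, with equality at $s'=s$. Hence
$$\dot\lambda_1=-\int_X\dot g(\nabla u,\nabla u)\,d\mu.$$
The gradient estimate of \cite{LY1} gives $|\nabla u|^2\leq C_n\lambda_1\sup u^2$. The heat kernel $H$ satisfies $H(x,x,D^2)\leq C_n/{\rm Vol}(X)$ by \cite{LY2}, so its eigenfunction expansion gives $\sup u^2\leq C_ne^{\lambda_1D^2}$. By (\ref{cheng}) this is bounded by a dimensional constant. Now (\ref{speed}) yields $|\dot\lambda_1|\leq C_n\lambda_1|\dot b|$, and we integrate. The last statement follows from (\ref{cheng}).
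\end{proof}

Notice that no lower bound for the volume of small balls was used.

\subsection{The H\"ormander argument}

We call an embedding $X\to\bP^N$ {\it orthonormal} if it is given by an $L^2$-orthonormal basis $\sigma=(\sigma_0,\dots,\sigma_N)$ of $H^0(X,L^m)$. The compactness theorem that we need is the following.

\begin{thm}[Donaldson-Sun \cite{DS}; see also \cite{Zh}]\label{DS}
Fix $n$, the volume $L^n$ and a number $D_0$. There are an integer $m$, which can be taken divisible by any given integer, and a constant $C$, such that the following hold for polarised Calabi-Yau manifolds with these invariants and diameter at most $D_0$.
\begin{enumerate}
\item $L^m$ is very ample, and an orthonormal basis satisfies $C^{-1}\leq|\sigma|\leq C$ and $|\nabla\sigma|\leq C$ everywhere.
\item Any sequence of orthonormally embedded such manifolds has a subsequence converging in a Hilbert scheme. The limit is a normal variety with canonical singularities and trivial canonical sheaf, embedded by a complete linear system.
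\end{enumerate}
\end{thm}

For $n$-dimensional cycles $Z,Z'$ in $\bP^N$, let $\delta(Z,Z')$ be the supremum of $|\int_Z\eta-\int_{Z'}\eta|$ over smooth $2n$-forms $\eta$ with $|d\eta|\leq1$.

\begin{prop}\label{horm}
Let $m$ be as in Theorem \ref{DS}. Suppose that $b$ and $b'$ are joined by a path of length $\ell$ along which the diameter is at most $D_0$. For any orthonormal embedding $\phi$ of $X_b$ there is an orthonormal embedding $\phi'$ of $X_{b'}$ with
$$\delta\big(\phi(X_b),\phi'(X_{b'})\big)\leq C\ell,$$
where $C$ depends only on $n$, $L^n$, $D_0$ and $m$.
\end{prop}

\begin{proof}
We use the identifications of 2.1. By Kodaira vanishing, the spaces of $J_s$-holomorphic sections form a smooth finite rank subbundle of the fixed Hilbert space $L^2(X,L^m)$. Transport the given basis along the path by requiring each $\dot\sigma_a$ to be orthogonal to the holomorphic sections. It remains an orthonormal basis.

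Differentiating the equation $\db_{J_s}\sigma_a=0$ gives $|\db\dot\sigma_a|\leq C_n|\dot J||\nabla\sigma_a|$. The metric is Ricci-flat, $L^m$ has curvature $m\omega$, and $\dot\sigma_a$ is orthogonal to the kernel of $\db$. So H\"ormander's estimate applies, and with Theorem \ref{DS} and (\ref{speed}) it gives
$$\|\dot\sigma_a\|_{L^2}\leq C\|\db\dot\sigma_a\|_{L^2}\leq C\|\dot J\|_{L^2}\leq C|\dot b|.$$
Let $\phi_s:X\to\bP^N$ be the map defined by the basis at time $s$. By Theorem \ref{DS} again, $|d\phi_s|\leq C$ and $|\dot\phi_s|\leq C|\dot\sigma|$. If $|d\eta|\leq1$, Stokes' theorem gives
$$\Big|\frac{d}{ds}\int_X\phi_s^*\eta\Big|=\Big|\int_X\phi_s^*\big(\dot\phi_s\,\lrcorner\,d\eta\big)\Big|\leq C\int_X|\dot\sigma|\,d\mu\leq C|\dot b|.$$
The Proposition follows by integration.
\end{proof}

\section{Distance near a normal crossing divisor}

\subsection{The norm of the volume form}

In this section the base is a polydisc with coordinates $(t_1,\dots,t_k,w)$, and the family is defined where $t_1\cdots t_k\neq0$. We assume that the monodromies on the primitive cohomology in degree $n$ are unipotent, with logarithms $N_1,\dots,N_k$. By the nilpotent orbit theorem \cite{Sch}, the Hodge filtration extends to Deligne's canonical extension of the cohomology bundle. We take $\Omega$ to be a frame for the extension of the line bundle $F^n$. Thus $\Omega(0)$ spans $F^n_\infty$.

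Write $y_j=-\log|t_j|$. After shrinking the polydisc and rescaling the coordinates, the estimates below hold for $y_j\geq1/2$ and $|w|\leq1$. We are interested in the region $y_j\geq1$. This is the union of $k!$ {\it sectors}, one for each ordering of the $y_j$. We describe the sector $y_1\geq\dots\geq y_k\geq1$, and we set $y_{k+1}=1$.

\begin{prop}\label{norm}
There are integers $d_1,\dots,d_k\in[0,n]$ with the following properties.
\begin{enumerate}
\item In the sector, $\|\Omega\|^2\asymp\prod_j(y_j/y_{j+1})^{d_j}$.
\item In the sector, any holomorphic section of the canonical extension has squared Hodge norm $O(y_1^n)$.
\item $d_j=0$ if and only if $(N_1+\dots+N_j)\Omega(0)=0$. In this case $(N_1+\dots+N_j)\Omega$ vanishes identically on $\{t_1=\dots=t_j=0\}$.
\item $d_k=0$ if and only if $N_a\Omega(0)=0$ for all $a$.
\end{enumerate}
\end{prop}

We give the proof in the Appendix. By (3) and (4), if $d_k=0$ then all the $d_j$ vanish, in every sector. In this case we say that the origin has {\it finite type}, and we set $Y=1$. Otherwise let $i$ be the first index with $d_i\geq1$, and set $Y=y_i$. In both cases
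\begin{equation}\label{Yn}
C^{-1}\leq\|\Omega\|^2\leq CY^n.
\end{equation}

The Weil-Petersson norm of $v$ is the norm of the $(n-1,1)$ component of $\nabla_v\Omega$, divided by $\|\Omega\|$. Here $\nabla$ is the Gauss-Manin connection. So
\begin{equation}\label{GM}
|v|\leq\|\nabla_v\Omega\|/\|\Omega\|.
\end{equation}
Also $|v|$ is bounded by a multiple of the Poincar\'e norm of $v$, by the Schwarz lemma for period maps \cite{Sch}. In particular, changing the angles $\arg t_j$ costs a bounded length.

\subsection{An upper bound for the distance}

\begin{prop}\label{length}
Fix a base point $b_0$ off the divisor. For all $b$ in the sector,
$$d(b_0,b)\leq\frac{\sqrt n}{2}\log Y+C.$$
\end{prop}

\begin{proof}
Keep $w$ and the angles fixed, and consider the path
$$y(s)=\big(\min(y_1,s),\dots,\min(y_k,s)\big),\qquad 1\leq s\leq y_1.$$
Its endpoint at $s=1$ lies in a fixed compact set off the divisor. For $y_{j+1}<s<y_j$ its velocity is $v_j=-\sum_{a\leq j}t_a\partial_{t_a}$. We estimate two parts of the path separately. Because angles can be changed at bounded cost, we may choose them differently on the two parts.

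{\bf Step 1: the range $s\geq Y$.} Here the index $j$ has $d_j=0$. The section $\nabla_{v_j}\Omega$ of the canonical extension is holomorphic. On $\{t_1=\dots=t_j=0\}$ it is a constant multiple of $(N_1+\dots+N_j)\Omega$, which is zero by Proposition \ref{norm}(3). So along the path its coefficients are $O(e^{-s})$. By Proposition \ref{norm}(2), (\ref{Yn}) and (\ref{GM}), the speed is at most $Cs^{n/2}e^{-s}$. This part of the path has bounded length.

{\bf Step 2: the range $1\leq s\leq Y$.} Let $\overline K(y)$ be the average of $K$ over the angles. It is convex, because $K$ is plurisubharmonic. Put $g(s)=\overline K(y(s))$. On each interval $(y_{j+1},y_j)$ the average over the angles of the squared speed is $g''(s)/4$. This is because $\log t_a=-y_a+i\arg t_a$, and the angular derivatives of $K$ average to zero. So the average length $\bar\ell$ of this part satisfies
\begin{equation}\label{CS}
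\bar\ell\leq\frac12\int_1^Y\sqrt{g''}\,ds\leq\frac12\Big(\int_1^Ysg''\,ds\Big)^{1/2}(\log Y)^{1/2},
\end{equation}
where the integrals are taken interval by interval.

By Proposition \ref{norm}(1), applied in all sectors, $\overline K$ changes by a bounded amount when the $y_a$ change by bounded factors. Apply this to the convex function $s\mapsto\overline K(s,\dots,s,y_{j+1},\dots,y_k)$ at the points $s/2$, $s$ and $2s$. We get $|sg'(s)|\leq C$, including the one-sided derivatives at the ends of each interval. Integration by parts on these intervals, of which there are at most $k$, gives
$$\int_1^Ysg''\,ds\leq g(1)-g(Y)+C\leq n\log Y+C.$$
In the last step we used (\ref{Yn}). So (\ref{CS}) gives $\bar\ell\leq\frac{\sqrt n}{2}\log Y+C$, and some choice of angles achieves this bound.
\end{proof}

\subsection{Points of finite type}

\begin{prop}\label{holder}
Suppose that the origin has finite type. Then near the origin $K$ extends to a continuous plurisubharmonic function, and $d(b,b')\leq C|b-b'|^{1/2}$ for all $b,b'$ off the divisor.
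\end{prop}

\begin{proof}
We have $\|\Omega\|\asymp1$. Apply Proposition \ref{norm}(3) to an ordering which begins with $a$. It shows that $N_a\Omega=0$ on $\{t_a=0\}$. So $\nabla\Omega$ has no poles, as a 1-form with values in the canonical extension. By Proposition \ref{norm}(2) and (\ref{GM}), the Euclidean gradients of $K$ and of the functions $d(b',\cdot)$ are bounded off the divisor by $C(\max_jy_j)^{n/2}$. This function lies in $L^p$ for every finite $p$. The divisor has real codimension two, so it is removable for $W^{1,p}$, and Morrey's inequality gives uniform H\"older bounds with exponent $1/2$. Finally, a continuous function which is plurisubharmonic off a divisor is plurisubharmonic.
\end{proof}

The use of Morrey's inequality for distance functions follows Yang Li \cite{Li}.

\section{Proof of Theorem \ref{main}}

We first define $M^+$. For sufficiently divisible $m$, the members of $M$, embedded by $|L^m|$, are parametrised by a locally closed subset $H_m^\circ$ of a Hilbert scheme of $\bP^N$. It is connected, and it is smooth because deformations are unobstructed \cite{Ti}. Since $H^1(X,{\cal O})=0$, we have $M=H_m^\circ/PGL(N+1)$. The distance on $M$ is the one induced by lengths of paths in $H^\circ_m$.

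In the closure of $H_m^\circ$, let $H_m$ be the open set of normal varieties which have canonical singularities and trivial canonical sheaf and are embedded by a complete linear system. The group acts properly on $H_m$ with finite stabilisers, and the quotient $M_m$ is a Hausdorff complex space (\cite[Chapter 8]{Vi}, \cite{Zh}). Let $H_m^\nu$ and $M_m^\nu$ be the normalisations, so that $M_m^\nu=H_m^\nu/PGL(N+1)$. If $m$ divides $m'$, the natural map $M_m^\nu\to M_{m'}^\nu$ is birational with finite fibres, and hence an open embedding. We define $M^+$ to be the union of the $M_m^\nu$. It contains $M$ as a dense open set.

Let $\widehat M$ be the Weil-Petersson completion of $M$.

\medskip

{\bf Step 1: extension to a resolution.} Let $\rho:\widetilde H\to H_m^\nu$ be a projective resolution, an isomorphism over $H_m^\circ$, such that the complement of $H_m^\circ$ is a simple normal crossing divisor. Zariski locally on $H_m$, choose a generator $\Omega'$ for the direct image of the relative dualising sheaf. It restricts to a generator of the canonical sheaf of each fibre. Put $K'=-\log\|\Omega'\|^2$.

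We use the following known fact. In a one-parameter smoothing of a variety with canonical singularities and trivial canonical sheaf, the norm of such a generator is bounded above and below (\cite{W1}, \cite[Appendix B]{RZ}, \cite{To}).

Near a boundary point of $\widetilde H$, pass to a branched cover with coordinates $(t,w)$ on which the monodromy is unipotent. Let $\Omega$ be as in Section 3. The ratio $\Omega'/\Omega$ is meromorphic, and has no zeros or poles off the boundary, so it is a unit times a monomial $t^\alpha$. Along a curve $t_j=z^{r_j}$, $w=0$, with all $r_j\geq1$, Proposition \ref{norm} gives
$$\|\Omega'\|^2\asymp|z|^{2\alpha\cdot r}\big|\log|z|\big|^{d_k}.$$
The left side is bounded above and below for every choice of $r$. So $\alpha=0$ and $d_k=0$, and Proposition \ref{holder} applies.

We conclude that the map $H_m^\circ\to M$ extends to a continuous map $\Psi:\widetilde H\to\widehat M$, and that $K'$ extends to a continuous plurisubharmonic function. Both extensions descend from the branched covers, because they are invariant on a dense set.

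\medskip

{\bf Step 2: $\Psi$ is constant on the fibres of $\rho$.} Such a fibre is projective and connected, since $H_m^\nu$ is normal. The function $K'$ is defined near the whole fibre, so it is constant on the fibre by the maximum principle. Any two points of the fibre are joined by a chain of curves. It therefore suffices to prove that $\Psi$ is constant along a small holomorphic disc $\gamma$ lying in the fibre and in a coordinate chart.

Choose translates $\gamma_\epsilon\to\gamma$ which are not contained in the boundary divisor. The subharmonic functions $K'\circ\gamma_\epsilon$ converge uniformly to a constant. Hence the Weil-Petersson area of $\gamma_\epsilon$ over any smaller disc tends to zero. The continuous function
$$f_\epsilon(z)=d\big(\Psi(\gamma_\epsilon(z)),\Psi(\gamma(0))\big)$$
is locally Lipschitz away from a discrete set, and its Dirichlet energy is bounded by a fixed multiple of this area. The $f_\epsilon$ converge locally uniformly to $d(\Psi(\gamma(z)),\Psi(\gamma(0)))$. So this limit is constant, and equal to zero.

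Since $\rho$ is proper, $\Psi$ descends to a continuous map on $H_m^\nu$. By density this map is invariant under the group, and compatible with changing $m$. We obtain a continuous map
$$\Phi:M^+\to\widehat M$$
which extends the identity of $M$.

\medskip

{\bf Step 3: $\Phi$ is proper and surjective.} Fix $x_0\in M$, and let $M(R)\subset M$ be the open ball of radius $R$ about $x_0$. By Proposition \ref{lip}, the diameter of the Ricci-flat metrics is bounded on $M(R)$. By Theorem \ref{DS}, $M(R)$ has compact closure in $M_m$ for a suitable $m$. Normalisation is finite, so $M(R)$ also has compact closure $\overline{M(R)}$ in $M_m^\nu\subset M^+$.

Because $M$ is dense and $\Phi$ is continuous, the preimage of the open ball of radius $R$ in $\widehat M$ lies in $\overline{M(R)}$. Thus $\Phi$ is proper. Its image is closed and dense, so $\Phi$ is surjective and closed balls in $\widehat M$ are compact.

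\medskip

{\bf Step 4: $\Phi$ is injective.} Suppose that $\Phi(x)=\Phi(x')$. Choose points $x_j\to x$ and $x_j'\to x'$ in $M$. Then $d(x_j,x_j')\to0$, so $x_j$ and $x_j'$ are joined by paths $\gamma_j$ whose lengths $\ell_j$ tend to zero. All these paths lie in one ball $M(R)$. Take $m$ as in Step 3. Passing to a subsequence, the paths converge in the Hausdorff sense to a compact connected set $\Gamma\subset\overline{M(R)}$ which contains $x$ and $x'$. We may also suppose that orthonormal embeddings of the manifolds $x_j$ converge to some $W\in H_m$.

Let $z\in\Gamma$ be the limit of points $z_j\in\gamma_j$. Proposition \ref{horm} provides orthonormal embeddings of the manifolds $z_j$ within $\delta$-distance $C\ell_j$ of those of the $x_j$. By Theorem \ref{DS}, a subsequence of these converges to some $W_z\in H_m$. The varieties $W$ and $W_z$ define the same current of integration, so they are equal. Since $M_m$ is Hausdorff, the image of $z$ in $M_m$ is the class of $W$.

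So the connected set $\Gamma$ lies in one fibre of the finite map $M_m^\nu\to M_m$. It is a single point, and $x=x'$.

\medskip

A proper continuous bijection onto a metric space is a homeomorphism. This proves Theorem \ref{main}.

\section{An upper bound for the first eigenvalue}

\subsection{A semistable model}

We return to a family $\cX\to B$ as in Theorem \ref{dist}. We use the semistable reduction theorem of Adiprasito, Liu and Temkin \cite{ALT}, in the following form.

Let $\overline\cX\to\overline B$ be a surjective morphism of projective varieties with irreducible general fibre, and let $Z\subset\overline\cX$ be a proper closed subset. Then there are a projective alteration $\overline B'\to\overline B$ and a projective modification $\cX'$ of the main component of the pulled-back family, with $\overline B'$ and $\cX'$ smooth. There are simple normal crossing divisors $W'\subset\overline B'$ and $Z'\subset\cX'$, where $Z'$ contains the exceptional locus and the preimages of $Z$ and $W'$. In suitable local coordinates, $W'=\{t_1\cdots t_k=0\}$, the divisor $Z'$ is a union of coordinate hyperplanes, and the map $\cX'\to\overline B'$ has the form
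\begin{equation}\label{ss}
t_j=\prod_{p\in I_j}x_p,\qquad j=1,\dots,k,
\end{equation}
with disjoint index sets $I_j$. The remaining base coordinates are among the coordinates on $\cX'$.

Before applying this we make two reductions. We pass to a finite cover of $B$ on which the monodromy group is neat, so that all local monodromies below are unipotent. We also shrink $B$ so that there is a nowhere zero algebraic relative $n$-form $\Omega_0$. We then compactify, and take $Z$ to be the complement of $\cX$.

Over $B'=\overline B'\setminus W'$, each fibre $X_b'$ of $\cX'$ is smooth and maps birationally to $X_b$. Fix a point $o\in W'$ and a small polydisc about it, and let $\Omega$ and $Y$ be as in Section 3.

\begin{prop}\label{eig}
Near $o$ we have $\lambda_1(X_b)\leq C/Y$.
\end{prop}

\subsection{Proof of Proposition \ref{eig}}

Since $\lambda_1$ is bounded above, we may assume that $Y$ is large. We work in the sector $y_1\geq\dots\geq y_k$, where $Y=y_i$ and $d_i\geq1$. The plan is to find a chart in which a definite fraction of $\mu$ is spread over a logarithmic length at least $Y$.

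\medskip

{\bf Step 1: the mass of a chart.} Cover the fibre of $\cX'$ over $o$ by finitely many polydisc charts of the form (\ref{ss}), centred at points of that fibre. They cover the nearby fibres too.

The zeros and poles of $\Omega_0$, as a relative form on $\cX'$, lie in $Z'$. The ratio $\Omega/\Omega_0$ is a unit times a monomial in $t$. So in each chart $\Omega$ is a product of three factors:
\begin{itemize}
\item a unit;
\item a monomial $\prod_px_p^{a_p}$ in the coordinates occurring in (\ref{ss}), times the relative logarithmic volume form in these coordinates;
\item a monomial in the remaining fibre coordinates, times their standard volume form. Its exponents are nonnegative, because $\Omega$ is holomorphic on $X_b'$.
\end{itemize}

Put $s_p=-\log|x_p|$. On the fibre, the $s_p$ with $p\in I_j$ range over the simplex where they are bounded below by a fixed constant and have sum $y_j$. Up to bounded factors, $|\Omega|^2$ induces the density $\exp(-2\sum a_ps_p)$ on the product of these simplices. Let $a^j=\min_{p\in I_j}a_p$, and let $e_j+1$ be the number of indices in $I_j$ attaining this minimum. The mass of $|\Omega|^2$ in a chart $U$ is then
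\begin{equation}\label{mass}
m_U(b)\asymp\prod_jy_j^{e_j}\,e^{-2a^jy_j},\qquad \sum_je_j\leq n.
\end{equation}
We have $\|\Omega\|^2\asymp\max_Um_U$. Since $\|\Omega\|^2$ grows at most polynomially in each $y_j$, all the $a^j$ are nonnegative.

\medskip

{\bf Step 2: choice of a chart.} For $A>1$, let $b^A$ be the point obtained from $b$ by multiplying $y_1,\dots,y_i$ by $A$. It lies in the same sector. By Proposition \ref{norm}(1),
$$\|\Omega(b^A)\|^2\geq cA\,\|\Omega(b)\|^2,$$
where here and in the next display $c>0$ is independent of $A$ and $b$. Choose a chart $U$ of largest mass at $b^A$, and put $e=e_1+\dots+e_i$ for this chart. By (\ref{mass}) and $a^j\geq0$, we have $m_U(b^A)\leq CA^em_U(b)$. Hence
$$\|\Omega(b)\|^2\geq m_U(b)\geq cA^{1-e}\,\|\Omega(b)\|^2.$$
Fix $A$ with $cA>1$. Then $e\geq1$, and $\mu(U)\geq cA^{1-n}$ on the fibre over $b$.

So there is an index $j\leq i$ with $e_j\geq1$, and $y_j\geq Y$. Choose $p\in I_j$ with $a_p=a^j$. Consider the part of $U$ where, for each $q\in I_j$ with $a_q>a^j$, the variable $s_q$ lies in a fixed bounded range. This part carries a definite fraction of $m_U(b)$. On it, the other variables indexed by $I_j$ are distributed uniformly, up to bounded factors, on a simplex of dimension $e_j\geq1$ and size $y_j+O(1)$. Therefore
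\begin{equation}\label{spread}
\mu\big(U\cap\{s_p\leq y_j/3\}\big)\geq c',\qquad \mu\big(U\cap\{s_p\geq2y_j/3\}\big)\geq c',
\end{equation}
for some $c'>0$ independent of $b$.

\medskip

{\bf Step 3: the test function.} Let $E$ be the component of $Z'$ given in $U$ by $x_p=0$. It lies over $W'$, so it does not meet $X_b'$. Let $\sigma_E$ be its defining section, and choose a smooth Hermitian metric with $|\sigma_E|\leq1$. There is a K\"ahler form $\theta$ on $\cX'$ such that $i\partial\db\log|\sigma_E|^2\geq-\theta$ for each of the finitely many $E$. On $X_b'$ put
$$u=\max\big(\log|\sigma_E|^2+2y_j,\ 0\big).$$
Then $0\leq u\leq2y_j$ and $i\partial\db u\geq-\theta$. Pulling $\omega$ back to $X_b'$, we get
$$\int i\partial u\wedge\db u\wedge\omega^{n-1}=-\int u\,i\partial\db u\wedge\omega^{n-1}\leq2y_j\int\theta\wedge\omega^{n-1}=Cy_j.$$
The last integral is an intersection number, so it does not depend on $b$.

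The map $X_b'\to X_b$ is an isomorphism away from an analytic subset of $X_b$ of codimension at least two. So $u$ defines a function in $W^{1,2}(X_b)$ with $\int|\nabla u|^2d\mu\leq Cy_j$. In $U$ we have $\log|\sigma_E|^2=-2s_p+O(1)$. By (\ref{spread}), the variance of $u$ with respect to $\mu$ is at least $c''y_j^2$. Hence $\lambda_1\leq C/y_j\leq C/Y$, which proves Proposition \ref{eig}.

\section{Completion of the proofs of Theorem \ref{dist} and Corollary \ref{wang}}

The lower bound in Theorem \ref{dist} follows from Proposition \ref{lip}. By (\ref{cheng}) we have $\lambda_k\leq C_nk^2\lambda_1$, so it is enough to prove the upper bound for $k=1$.

Take the model of Section 5 and a base point $b_0'\in B'$. Cover $W'$ by finitely many polydiscs in which Propositions \ref{length} and \ref{eig} hold. The rest of $\overline B'$ is a compact subset of $B'$. Combining the two Propositions, we obtain
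$$d(b_0',b)\leq\frac{\sqrt n}{2}\log\frac{1}{\lambda_1(X_b)}+C\qquad{\rm for\ all}\ b\in B'.$$
The map $B'\to B$ preserves the lengths of paths and has dense image. Both sides of the inequality are continuous on $B$, so it holds on $B$ with a larger constant. This is the required bound. For a component $M$ of the moduli space, apply it to a connected component of the Hilbert scheme of smooth embedded members which maps onto $M$. The projection to $M$ does not increase distances, and Proposition \ref{lip} holds for paths in $M$. This proves Theorem \ref{dist}.

Now consider Corollary \ref{wang}. Suppose that $N_jF^n_\infty=0$ for all $j$. Then $o$ has finite type, and Step 1 in the proof of Proposition \ref{length} shows that the path $y=(s,\dots,s)$, $s\to\infty$, has finite length.

For the converse, choose the model of Section 5 so that $\overline B'$ maps onto the given $\overline B$. Where the monodromy is unipotent, the canonical extension commutes with pull-back. So a frame $\Omega$ near $o$ pulls back to a frame near each point over $o$. By (\ref{Yn}) and Proposition \ref{eig}, followed by density and continuity,
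$$\|\Omega\|^2\leq C\lambda_1^{-n}\qquad{\rm near}\ o.$$
Along a path of finite length $\lambda_1$ is bounded below, by Proposition \ref{lip}, and so $\|\Omega\|$ is bounded. But if some $N_jF_\infty^n$ is nonzero then $d_k\geq1$ in every sector. Proposition \ref{norm}(1) then gives $\|\Omega\|^2\geq c\min_jy_j$, which tends to infinity along any path converging to $o$. This finishes the proof.

\section{Appendix: Proof of Proposition \ref{norm}}

Estimates of this kind are familiar to Hodge theorists. We give a derivation because we need a two-sided bound on whole sectors.

Trivialise the canonical extension in the usual way, untwisting the flat sections by exponentials of the $N_a$. Call the resulting fixed vector space $H$. The Hodge filtration becomes a holomorphic family $F(t,w)$ of filtrations of $H$, defined on the full polydisc. Let $W^j$ be the monodromy weight filtration of $N_1+\dots+N_j$, centred at $0$. We use two results.

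\begin{itemize}
\item (\cite{Sch,CK}.) At a boundary point where exactly the $t_a$ with $a\in I$ vanish, the weight filtration of $\sum_{a\in I}N_a$, shifted by $n$, and the limiting Hodge filtration form a mixed Hodge structure. Its Hodge types $(p,q)$ have $0\leq p,q\leq n$, and the $N_a$ with $a\in I$ are morphisms of type $(-1,-1)$. If $I\supset\{1,\dots,j\}$, then each $W^j_l$ is a mixed Hodge substructure, and the weights on ${\rm Gr}^{W^j}_l$ are symmetric about $n+l$.
\item (\cite[Theorem 5.21]{CKS}, \cite[\S3.4]{Ka}.) There is a splitting $H=\bigoplus H_l$, indexed by $l=(l_1,\dots,l_k)$ with $|l_j|\leq n$, such that $W^j_r=\bigoplus_{l_j\leq r}H_l$ for all $j$ and $r$. In the sector, locally uniformly in $w$, the Hodge norm of $v=\sum v_l$ satisfies
\begin{equation}\label{cks}
\|v\|^2\asymp\sum_l|v_l|^2\rho^l,\qquad\rho^l=\prod_j(y_j/y_{j+1})^{l_j}.
\end{equation}
\end{itemize}

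Item (2) of the Proposition is immediate from (\ref{cks}). Let $S_j=\{t_1=\dots=t_j=0\}$, and define $d_j$ to be the least integer with $\Omega(0)\in W^j_{d_j}$.

We claim that $\dim(F^p\cap W^j_l)$ is constant on $S_j$ near the origin, for all $p$ and $l$. At any point of $S_j$, Hodge symmetry shows that $\sum_{p\geq1}\dim(F^p\cap W_l^j)$ is half the sum of the weights of $W^j_l$, counted with multiplicity. By the symmetry of the weights on the graded pieces, this equals $\frac12\sum_{r\leq l}(n+r)\dim{\rm Gr}^{W^j}_r$, which does not depend on the point. Each term $\dim(F^p\cap W^j_l)$ is upper semicontinuous, so each is constant near the origin, as claimed.

In particular $\Omega$ lies in $W^j_{d_j}$, and not in $W^j_{d_j-1}$, along $S_j$. At a general point of $S_j$ the line $F^n$ therefore has type $(n,d_j)$, so $0\leq d_j\leq n$. If $d_j=0$, then for $a\leq j$ the vector $N_a\Omega$ has type $(n-1,-1)$ there. It must vanish, and by continuity it vanishes on all of $S_j$. Conversely, the kernel of $N_1+\dots+N_j$ is contained in $W^j_0$. This proves (3) and (4).

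For (1), write $\Omega=\sum c_l(t,w)$, with $c_l$ holomorphic and taking values in $H_l$. Put ${\bf d}=(d_1,\dots,d_k)$. At the origin $\Omega(0)\in\bigcap_jW^j_{d_j}$. On the other hand $F^n\cap W^j_{d_j-1}=0$ for each $j$. Morphisms of mixed Hodge structures are strict, so $F^n\cap\sum_jW^j_{d_j-1}=0$. It follows that $c_{\bf d}(0)\neq0$, and (\ref{cks}) gives $\|\Omega\|^2\geq c\rho^{\bf d}$ on a small polydisc.

For the upper bound we examine each term of (\ref{cks}). If $l_j\leq d_j$ for all $j$, then $\rho^l\leq\rho^{\bf d}$. Otherwise let $j$ be the first index with $l_j>d_j$. Then $c_l$ vanishes on $S_j$, so $|c_l|\leq C\max_{a\leq j}|t_a|=Ce^{-y_j}$. Also
$$\rho^l/\rho^{\bf d}\leq\prod_{a\geq j}(y_a/y_{a+1})^n=y_j^n.$$
So in every case $|c_l|^2\rho^l\leq C\rho^{\bf d}$. This proves (1).

\begin{thebibliography}{99}
\bibitem{ALT} K. Adiprasito, G. Liu and M. Temkin. Logarithmic semistable reduction. arXiv:1810.03131.
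\bibitem{An} M. Anderson. The $L^2$ structure of moduli spaces of Einstein metrics on 4-manifolds. Geom. Funct. Anal. 2 (1992).
\bibitem{AR} A. Ashmore and F. Ruehle. Moduli-dependent KK towers and the swampland distance conjecture on the quintic Calabi-Yau manifold. Phys. Rev. D 103 (2021).
\bibitem{CK} E. Cattani and A. Kaplan. Polarized mixed Hodge structures and the local monodromy of a variation of Hodge structure. Invent. Math. 67 (1982).
\bibitem{CKS} E. Cattani, A. Kaplan and W. Schmid. Degeneration of Hodge structures. Ann. of Math. 123 (1986).
\bibitem{CDS} X. Chen, S. Donaldson and S. Sun. K\"ahler-Einstein metrics on Fano manifolds, III: limits as cone angle approaches $2\pi$ and completion of the main proof. J. Amer. Math. Soc. 28 (2015).
\bibitem{Ch} S.-Y. Cheng. Eigenvalue comparison theorems and its geometric applications. Math. Z. 143 (1975).
\bibitem{DS} S. Donaldson and S. Sun. Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry. Acta Math. 213 (2014).
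\bibitem{GPV} T. Grimm, E. Palti and I. Valenzuela. Infinite distances in field space and massless towers of states. J. High Energy Phys. 08 (2018).
\bibitem{Ka} M. Kashiwara. The asymptotic behavior of a variation of polarized Hodge structure. Publ. RIMS 21 (1985).
\bibitem{KT} R. Kobayashi and A. Todorov. Polarized period map for generalized K3 surfaces and the moduli of Einstein metrics. Tohoku Math. J. 39 (1987).
\bibitem{Lee} T.-J. Lee. A Hodge theoretic criterion for finite Weil-Petersson degenerations over a higher dimensional base. Math. Res. Lett. 25 (2018).
\bibitem{LY1} P. Li and S.-T. Yau. Estimates of eigenvalues of a compact Riemannian manifold. Proc. Sympos. Pure Math. 36 (1980).
\bibitem{LY2} P. Li and S.-T. Yau. On the parabolic kernel of the Schr\"odinger operator. Acta Math. 156 (1986).
\bibitem{Li} Y. Li. On collapsing Calabi-Yau fibrations. J. Differential Geom. 117 (2021).
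\bibitem{LT} Y. Li and V. Tosatti. Diameter bounds for degenerating Calabi-Yau metrics. J. Differential Geom. 127 (2024).
\bibitem{OV} H. Ooguri and C. Vafa. On the geometry of the string landscape and the swampland. Nuclear Phys. B 766 (2007).
\bibitem{RZ} X. Rong and Y. Zhang. Continuity of extremal transitions and flops for Calabi-Yau manifolds, with Appendix B by M. Gross. J. Differential Geom. 89 (2011).
\bibitem{Sch} W. Schmid. Variation of Hodge structure: the singularities of the period mapping. Invent. Math. 22 (1973).
\bibitem{Schu} G. Schumacher. On the geometry of moduli spaces. Manuscripta Math. 50 (1985).
\bibitem{Ta} S. Takayama. On moderate degenerations of polarized Ricci-flat K\"ahler manifolds. J. Math. Sci. Univ. Tokyo 22 (2015).
\bibitem{Ti} G. Tian. Smoothness of the universal deformation space of compact Calabi-Yau manifolds and its Petersson-Weil metric. In Mathematical aspects of string theory, World Scientific, 1987.
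\bibitem{To} V. Tosatti. Families of Calabi-Yau manifolds and canonical singularities. Int. Math. Res. Not. (2015).
\bibitem{Vi} E. Viehweg. Quasi-projective moduli for polarized manifolds. Springer, 1995.
\bibitem{W1} C.-L. Wang. On the incompleteness of the Weil-Petersson metric along degenerations of Calabi-Yau manifolds. Math. Res. Lett. 4 (1997).
\bibitem{W2} C.-L. Wang. Quasi-Hodge metrics and canonical singularities. Math. Res. Lett. 10 (2003).
\bibitem{Zh} Y. Zhang. Completion of the moduli space for polarized Calabi-Yau manifolds. J. Differential Geom. 103 (2016).
\end{thebibliography}

\end{document}
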